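# Nehari's theorem for Helson matrices: the critical Schatten exponent is 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every multiplicative Hankel form in the Schatten class $\mathcal S_4$ has a bounded symbol, with constant 1. This extends Helson's theorem for $\mathcal S_2$ to the optimal range and disproves a conjecture of Brevig and Perfekt. Immediately beyond $\mathcal S_4$ there are forms with no symbol in any $L^q$, $q>2$. We also prove a second conjecture of Brevig and Perfekt: the weak product $\mathscr H^2\odot\mathscr H^2$ is strictly smaller than the skew product.

## 1. Introduction

Let $\mathscr H^p$ be the Hardy space of Dirichlet series. The Bohr lift $z_j=p_j^{-s}$, where $p_j$ is the $j$th prime, identifies it with $H^p(\mathbb T^\infty)$. A multiplicative Hankel matrix, or *Helson matrix*, $(\rho_{mn})_{m,n\ge1}$ with $\rho\in\ell^2$ then becomes
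$$H_\varphi=\big(\widehat\varphi(\alpha+\beta)\big)_{\alpha,\beta\ge0},\qquad \varphi\in H^2(\mathbb T^\infty),$$
indexed by finitely supported multi-indices. A *symbol* of $H_\varphi$ is a function $\psi\in L^2(\mathbb T^\infty)$ with $\widehat\psi(\alpha)=\widehat\varphi(\alpha)$ for all $\alpha\ge0$. We write $s_n$ for singular values and $\mathcal S_p$ for the Schatten classes. Integrals over tori use normalized Haar measure.

### Previous results

Helson [7] proved that every $H_\varphi\in\mathcal S_2$ has a bounded symbol. Ortega-Cerdà and Seip [10] showed that some bounded $H_\varphi$ has none. Brevig and Perfekt [3] found such examples in $\mathcal S_p$ for $p>5.738\ldots$.

In [4], Brevig and Perfekt embedded arbitrary matrices isometrically into Hankel forms on the subspace $\mathscr H^2_0$ of series without constant term. They deduced two results on $\mathscr H_0^2$ and conjectured both for $\mathscr H^2$:

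1. For every $p>2$, some form in $\mathcal S_p$ has no bounded symbol [4, Theorem 6 and Conjecture 1].
2. The weak product is strictly contained in the skew product [4, Theorem 12 and Conjecture 2].

The best result on the first conjecture is due to Bampouras [1] (October 2026), who found examples for every $p>4$. In a fixed finite dimension, Schatten class Hankel operators do have bounded symbols; see Bampouras–Perfekt [2] and Li–Wang [9]. On $\mathbb T^\infty$, Helson's theorem remained the best positive result, leaving $2<p\le4$ open. To my knowledge, the second conjecture was also open.

### New results

**Theorem A.** *If $H_\varphi\in\mathcal S_4$, then $H_\varphi$ has a symbol $\psi$ with $\|\psi\|_\infty\le\|H_\varphi\|_{\mathcal S_4}$. Equivalently, for all analytic polynomials $f$,*
$$|\langle f,\varphi\rangle|\le\|f\|_1\,\|H_\varphi\|_{\mathcal S_4}.\tag{1}$$

The constant 1 is attained at $f=\varphi=1$. The next theorem shows that the hypothesis is sharp in a strong sense.

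**Theorem B.** *Let $\Phi:[0,\infty)\to[0,\infty)$ be nondecreasing, with $\Phi(x)=o(x^4)$ as $x\to0$. There is a compact $H_\varphi$ with $\sum_n\Phi(s_n(H_\varphi))<\infty$ that has no symbol in $L^q(\mathbb T^\infty)$ for any $q>2$.*

This strengthens [1] in both the singular value condition and the conclusion. For example, $\Phi(x)=x^4/\log(e+1/x)$ gives a single matrix that lies in $\mathcal S_p$ for all $p>4$. Combining the two theorems:

> Every Helson matrix in $\mathcal S_p$ has a bounded symbol if and only if $p\le4$.

In particular, Conjecture 1 of [4] is false. Conjecture 2, on the other hand, is true.

**Theorem C.** *There is a bounded Helson matrix $(\rho_{mn})_{m,n\geq 1}$ for which the matrix*
$$\Big(\frac{\log n}{\log mn}\,\rho_{mn}\Big)_{m,n\ge1},\tag{2}$$
*with $(1,1)$ entry $0$, is unbounded. Consequently $\mathscr H^2\odot\mathscr H^2\subsetneq\partial^{-1}(\mathscr H^2\odot\partial\mathscr H^2)$.*

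Here, as in [4], the two spaces are completions under the norm $\inf\sum_k\|f_k\|_2\|g_k\|_2$. For the weak product the infimum is over finite representations $F=\sum f_kg_k$. For the skew product it is over $F'=\sum f_kg_k'$, and $|F(+\infty)|$ is added. The proof of Theorem C includes an isometric embedding of finite matrices into Hankel forms on the full space $\mathscr H^2$.

Like Helson's theorem, Theorem A is proved by induction on the number of variables. The inductive step uses a random walk on the Möbius group. It is inspired by Eldan's stochastic localization [6] and uses the conformal barycenter of Douady and Earle [5]. Theorems B and C build on the tensor power idea of [10] and the bilinear symbols of [4].

## 2. The $\mathcal S_4$ norm

Write $S^{*\gamma}\varphi=\sum_{\alpha\ge0}\widehat\varphi(\alpha+\gamma)z^\alpha$ for the backward shifts. For other exact formulas for $\mathcal S_4$ norms of Hankel operators, see [8, 11].

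**Lemma 1.** *If $\varphi$ is holomorphic near $\overline{\mathbb D}{}^d$, then*
$$\|H_\varphi\|_{\mathcal S_4}^4=\sum_{\gamma\in\mathbb N_0^d}\|S^{*\gamma}\varphi\|_{L^4(\mathbb T^d)}^4.$$

*Proof.* The left side is
$$\|H_\varphi^*H_\varphi\|_{\mathcal S_2}^2=\sum_{\alpha,\beta}|\langle S^{*\alpha}\varphi,S^{*\beta}\varphi\rangle|^2.$$
Each pair $(\alpha,\beta)$ is uniquely of the form $(\gamma+\nu^+,\gamma+\nu^-)$ with $\gamma\in\mathbb N_0^d$ and $\nu\in\mathbb Z^d$, where $\nu^\pm$ are the positive and negative parts of $\nu$. With $g=S^{*\gamma}\varphi$,
$$\langle S^{*\alpha}\varphi,S^{*\beta}\varphi\rangle=\sum_{\delta\ge0}\widehat g(\delta+\nu^+)\overline{\widehat g(\delta+\nu^-)}=\widehat{|g|^2}(\nu).$$
Sum over $\nu$ by Parseval's identity, and then over $\gamma$. ∎

Let $Y$ be a finite-dimensional subspace of $L^4(\Omega)$, where $\Omega$ is $\sigma$-finite. For a $Y$-valued function $g$ holomorphic near $\overline{\mathbb D}$, put
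$$I(g)=\sum_{k\ge1}\int_{\mathbb T}\|S^{*k}g\|_Y^4.$$
Adding a constant to $g$ does not change $I(g)$. The next lemma expresses the classical Möbius invariance of Hankel operators.

**Lemma 2.** *$I(g\circ m)=I(g)$ for every $m\in\operatorname{Aut}(\mathbb D)$.*

*Proof.* By Tonelli's theorem we may assume that $g$ is scalar. By Lemma 1, $I(g)^{1/4}$ is the $\mathcal S_4$ norm of the integral operator on $L^2(\mathbb T)$ with kernel
$$K_g(z,\zeta)=\frac{g(z)-g(\zeta)}{z-\zeta}=\sum_{j,k\ge0}\widehat g(j+k+1)z^j\zeta^k.$$
Since $m(z)-m(\zeta)=(z-\zeta)\sqrt{m'(z)}\sqrt{m'(\zeta)}$, we have
$$K_{g\circ m}(z,\zeta)=\sqrt{m'(z)}\,K_g(m(z),m(\zeta))\sqrt{m'(\zeta)}.$$
The map $f\mapsto\sqrt{m'}\,(f\circ m)$ is unitary on $L^2(\mathbb T)$. Hence the two operators have the same singular values. ∎

## 3. Proof of Theorem A

The inductive step is the following vector-valued inequality in one variable.

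**Proposition 3.** *Let $X$ be a finite-dimensional complex normed space and $Y$ a finite-dimensional subspace of $L^4(\Omega)$. Let $[x,y]$ be linear in $x\in X$ and conjugate-linear in $y\in Y$, with $|[x,y]|\le\|x\|\|y\|$. For $F$ and $\varphi$ holomorphic near $\overline{\mathbb D}$, with values in $X$ and $Y$ respectively, set*
$$A=\int_{\mathbb T}\|F\|,\qquad B=\sum_{k\ge0}\int_{\mathbb T}\|S^{*k}\varphi\|^4,\qquad C=\int_{\mathbb T}[F,\varphi].$$
*Then $|C|\le AB^{1/4}$.*

The inequality is easy when $F$ is a scalar function times a fixed vector. We move $(F,\varphi)$ randomly towards that case, preserving the means of $B$ and $C$ and keeping $A$ almost constant.

*Proof.* Denote the given functions by $F_0,\varphi_0$ and their quantities by $A_0,B_0,C_0$. We may assume $F_0\not\equiv0$. By approximating with $F_0(\rho z)$, $\rho\uparrow1$, we may also assume that $F_0$ has no zeros on $\mathbb T$. Normalize so that $A_0=1$.

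A *state* is a triple $(F,\varphi,M)$ such that:

- $M\in\operatorname{Aut}(\mathbb D)$;
- $F=h\cdot(F_0\circ M)$, where $h$ is scalar, holomorphic and zero-free near $\overline{\mathbb D}$;
- $\varphi$ is $Y$-valued and holomorphic near $\overline{\mathbb D}$.

To a state we attach $A,B,C$ as above, and also
$$w=\|F\|\ \text{ on }\mathbb T,\qquad \mu=\int_{\mathbb T}Mw,\qquad \Delta=A-|\mu|\ge0.$$
Note that
$$B=I(z\varphi)=\int_{\mathbb T}\|\varphi\|^4+I(\varphi).\tag{3}$$

**Step 1: an estimate in terms of $\Delta$.** We claim that there is a constant $K$, depending only on $X$ and $F_0$, such that every state satisfies
$$|C|\le\big(A+K\sqrt{A\Delta}\big)B^{1/4}.\tag{4}$$

For $x\in X$, the scalar function $u=\overline{[x,\varphi]}$ is holomorphic, and $|S^{*k}u|\le\|x\|\|S^{*k}\varphi\|$ pointwise. Lemma 1 gives $\|H_u\|\le\|H_u\|_{\mathcal S_4}\le\|x\|B^{1/4}$. Every scalar $g\in H^1(\mathbb T)$ factors as $g_1g_2$ with $g_1,g_2\in H^2(\mathbb T)$ and $\|g_1\|_2\|g_2\|_2=\|g\|_1$. Hence
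$$\Big|\int[gx,\varphi]\Big|=|\langle g_1g_2,u\rangle|\le\|g\|_1\|x\|B^{1/4}.\tag{5}$$
Expanding in a fixed basis of $X$, we get a constant $K_X$ such that every $X$-valued $E\in H^1$ satisfies
$$\Big|\int[E,\varphi]\Big|\le K_XB^{1/4}\int\|E\|.\tag{6}$$

Choose $\zeta\in\mathbb T$ with $\bar\zeta\mu=|\mu|$, so that $\int|M-\zeta|^2w=2\Delta$. Put $x=F_0(\zeta)$ and $E=F-hx$. Let $L$ be a Lipschitz constant of $F_0$ on $\mathbb T$, and let $\delta=\min_{\mathbb T}\|F_0\|>0$. Since $|h|\le w/\delta$, the Cauchy–Schwarz inequality gives
$$\int\|E\|\le\frac L\delta\int|M-\zeta|\,w\le\frac L\delta\sqrt{2A\Delta}.$$
Also $\|h\|_1\|x\|\le A+\int\|E\|$. Applying (5) to $hx$ and (6) to $E$ proves (4).

**Step 2: centering.** Call a state *centered* if $\int zw=0$. We claim that every state can be replaced by a centered one with the same $A,B,C,\mu$.

For $m\in\operatorname{Aut}(\mathbb D)$, put $g=z\varphi$ and define a new state by
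$$\widetilde F=m'\cdot(F\circ m),\qquad z\widetilde\varphi=g\circ m-g(m(0)),\qquad\widetilde M=M\circ m.$$
Then $\widetilde w=|m'|\,(w\circ m)$, so $A$ and $\mu$ are unchanged. By Lemma 2 and the first equality in (3), so is $B$. Moreover,
$$C=\frac1{2\pi i}\oint_{\mathbb T}[F,g]\,dz=\frac1{2\pi i}\oint_{\mathbb T}[\widetilde F,g\circ m]\,dz=\frac1{2\pi i}\oint_{\mathbb T}[\widetilde F,z\widetilde\varphi]\,dz=\widetilde C,$$
where the third equality holds because $\oint\widetilde F\,dz=0$.

It remains to choose $m$ so that $\int z\widetilde w=\int m^{-1}(z)w(z)$ vanishes. Since $w$ is bounded and $\int w>0$, the function
$$a\mapsto\int_{\mathbb T}\log\frac{|1-\bar az|^2}{1-|a|^2}\,w(z),\qquad a\in\mathbb D,$$
tends to $+\infty$ as $|a|\to1$. At a minimum point, its $\bar a$-derivative
$$-\frac1{1-|a|^2}\int_{\mathbb T}\frac{z-a}{1-\bar az}\,w(z)$$
vanishes. Take $m^{-1}(z)=(z-a)/(1-\bar az)$.

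**Step 3: a random move.** Fix $0<r\le1/2$ and a centered state. For $\xi\in\mathbb D$, let $m_\xi(z)=(z+\xi)/(1+\bar\xi z)$ and consider the state
$$(F\circ m_\xi,\ \varphi\circ m_\xi,\ M\circ m_\xi).$$
Its quantities $A(\xi),C(\xi),\mu(\xi)$ are the Poisson integrals at $\xi$ of $w$, $[F,\varphi]$ and $Mw$. By Lemma 2 and the second equality in (3), $B(\xi)$ is the Poisson integral of $\|\varphi\|^4$ plus the constant $I(\varphi)$. Thus, if $\xi$ is uniformly distributed on $|\xi|=r$,
$$\mathbb E\,B(\xi)=B,\qquad\mathbb E\,C(\xi)=C.\tag{7}$$

Since $\widehat w(\pm1)=0$ and $|\widehat w(n)|\le A$,
$$\mathbb E\,A(\xi)^2=\sum_{n\in\mathbb Z}r^{2|n|}|\widehat w(n)|^2\le(1+3r^4)A^2.\tag{8}$$

Write $M(z)=\lambda(z+b)/(1+\bar bz)$ with $|\lambda|=1$ and $|b|<1$. On $\mathbb T$ we have $\bar zM+\bar bM=\lambda(1+b\bar z)$. Integrating against $w$ gives
$$\widehat{Mw}(1)=\lambda A-\bar b\mu,$$
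which has modulus at least $\Delta$. By Parseval's identity again,
$$\mathbb E\,|\mu(\xi)|^2\ge|\mu|^2+r^2\Delta^2.\tag{9}$$

Only finitely many continuous functions of $\xi$ occur in (7)–(9). By Carathéodory's convexity theorem, some finitely supported distribution on $|\xi|=r$ gives them the same expectations. We use that distribution, so no measurability questions arise below.

**Step 4: iteration.** Let $N\ge8$ and $r=N^{-1/3}$. Start from $(F_0,\varphi_0,\mathrm{id})$ and perform $N$ rounds, each consisting of centering followed by a random move. A subscript $n$ denotes the value after $n$ rounds. By (7) and (8), for $n\le N$,
$$\mathbb EB_n=B_0,\qquad\mathbb EC_n=C_0,\qquad\mathbb EA_n^2\le(1+3r^4)^N\le e^{3r}.$$
By (9),
$$r^2\sum_{n=0}^{N-1}\mathbb E\Delta_n^2\le\mathbb E|\mu_N|^2\le\mathbb EA_N^2\le e^{3r}.$$
Since $Nr^2=1/r$, some $n<N$ has $\mathbb E\Delta_n^2\le re^{3r}$, and hence $\mathbb E(A_n\Delta_n)\le r^{1/2}e^{3r}$. For this $n$, (4) and the Cauchy–Schwarz and Jensen inequalities give
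$$\begin{aligned}|C_0|\le\mathbb E|C_n|&\le\Big((\mathbb EA_n^2)^{1/2}+K\big(\mathbb E(A_n\Delta_n)\big)^{1/2}\Big)\big(\mathbb EB_n^{1/2}\big)^{1/2}\\&\le e^{3r/2}\big(1+Kr^{1/4}\big)B_0^{1/4}.\end{aligned}$$
The constant $K$ does not depend on $N$. Letting $N\to\infty$ gives $|C_0|\le B_0^{1/4}$. ∎

**Proof of Theorem A.** We first prove (1) for polynomials $f,\varphi$ in $d$ variables, by induction on $d$. The case $d=0$ is trivial.

For the inductive step, let $\mathcal P$ be the space of polynomials in $z_2,\dots,z_d$ of degree at most $\max(\deg f,\deg\varphi)$. Let $X$ be $\mathcal P$ with the $L^1(\mathbb T^{d-1})$ norm, and let $Y$ be $\mathcal P$ with the norm $\|y\|_Y=\|H_y\|_{\mathcal S_4}$. By Lemma 1, the map $y\mapsto(S^{*\gamma}y)_\gamma$ is a linear isometry of $Y$ into $L^4(\mathbb T^{d-1}\times\mathbb N_0^{d-1})$. The induction hypothesis says that $|\langle x,y\rangle|\le\|x\|_X\|y\|_Y$.

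Regard $f$ and $\varphi$ as polynomials in $z_1$ with values in $X$ and $Y$. Then $A=\|f\|_1$ and $C=\langle f,\varphi\rangle$, while $B=\|H_\varphi\|_{\mathcal S_4}^4$ by Lemma 1. Proposition 3 gives (1).

Now let $H_\varphi\in\mathcal S_4$ be arbitrary, and let $f$ be a polynomial in $z_1,\dots,z_d$. Setting the other variables in $\varphi$ equal to zero compresses $H_\varphi$ and leaves $\langle f,\varphi\rangle$ unchanged. Rotating the variables multiplies $H_\varphi$ on both sides by diagonal unitaries, so taking Fejér means does not increase the $\mathcal S_4$ norm. Apply (1) to the Fejér means and pass to the limit.

Finally, the Hahn–Banach theorem extends $f\mapsto\langle f,\varphi\rangle$ to $L^1(\mathbb T^\infty)$ with norm at most $\|H_\varphi\|_{\mathcal S_4}$. This provides $\psi$. ∎

Although $\mathscr H^1\ne\mathscr H^2\odot\mathscr H^2$ by [10], Theorem A gives a substitute for weak factorization.

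**Corollary 4.** *Every $f\in\mathscr H^1$ is a coefficientwise convergent sum $f=\sum_j\lambda_jg_jh_j$, where $(g_j)$ and $(h_j)$ are orthonormal sequences in $\mathscr H^2$ and $\|\lambda\|_{\ell^{4/3}}\le\|f\|_{\mathscr H^1}$.*

*Proof.* Write $f=\sum a_nn^{-s}$. By Theorem A, the functional $(\rho_{mn})\mapsto\sum a_n\rho_n$, defined for finitely supported $\rho$, has norm at most $\|f\|_{\mathscr H^1}$ with respect to $\mathcal S_4$. Extend it to $\mathcal S_4$. This gives a matrix $(k_{lm})$ of $\mathcal S_{4/3}$ norm at most $\|f\|_{\mathscr H^1}$ with $\sum_{lm=n}k_{lm}=a_n$ for all $n$. Its singular value decomposition is the required representation. ∎

## 4. Proof of Theorem B

We use the fact that $H_{fg}=H_f\otimes H_g$ when $f$ and $g$ depend on disjoint sets of variables.

**The building block.** Let $0<t<1$, and put
$$\ell=(u+v)/\sqrt2,\qquad g_0=\sqrt{1-t},\qquad g_1=\sqrt t\,\ell.$$
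The operator $H_\ell$ interchanges $1$ and $\ell$ and vanishes on their orthogonal complement. Writing $P_1,P_\ell$ for the projections onto these two unit vectors, we obtain
$$H_{g_0}^*H_{g_0}+H_{g_1}^*H_{g_1}=P_1+tP_\ell,\qquad|g_0|^2+|g_1|^2=1+t\operatorname{Re}(u\bar v)\ \text{ on }\mathbb T^2.\tag{10}$$

Fix an integer $k\ge1$, let $N=\lceil k/t^2\rceil$, and let $L$ be a large integer. For $\varepsilon\in\{0,1\}^N$, define, with all variables distinct,
$$g_\varepsilon=\prod_{j=1}^Ng_{\varepsilon_j}(u_j,v_j),\qquad Q_\varepsilon=\frac1{\sqrt L}\sum_{l=1}^Lx_{\varepsilon,l}\,y_{\varepsilon,l},\qquad\varphi_k=\sum_\varepsilon g_\varepsilon Q_\varepsilon.$$

**Norms of $\varphi_k$.** The $Q_\varepsilon$ are orthonormal. By (10), the mean of $|\varphi_k|^2$ over the $x,y$ variables is $\prod_j(1+t\operatorname{Re}u_j\bar v_j)$. In particular $\|\varphi_k\|_2=1$.

For $1<r<2$, Taylor's theorem gives $c_r>0$ such that $(1+x)^{r/2}\le1+rx/2-2c_rx^2$ on $[-1,1]$. Jensen's inequality in the $x,y$ variables then yields
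$$\|\varphi_k\|_r^r\le\Big(\int_0^{2\pi}(1+t\cos\theta)^{r/2}\frac{d\theta}{2\pi}\Big)^N\le(1-c_rt^2)^N\le e^{-c_rk}.\tag{11}$$

**Singular values.** Sort the rows and columns of $H_{\varphi_k}$ by their total degree in the $x,y$ variables. The nonzero blocks have degrees $(2,0)$, $(0,2)$ and $(1,1)$. They occupy disjoint rows and disjoint columns.

- The $(2,0)$ block $Z$ satisfies $Z^*Z=\sum_\varepsilon H_{g_\varepsilon}^*H_{g_\varepsilon}=(P_1+tP_\ell)^{\otimes N}$. Its nonzero singular values are $t^{|\varepsilon|/2}$, $\varepsilon\in\{0,1\}^N$.
- The $(0,2)$ block is the transpose of $Z$.
- The $(1,1)$ block is, up to permutations, the direct sum of $2L$ copies of each $L^{-1/2}H_{g_\varepsilon}$. Its $\mathcal S_4$ norm tends to $0$ as $L\to\infty$.

Choose $L$ so that this last norm is at most $\sqrt t$. The singular values of $H_{\varphi_k}$ then satisfy
$$s_1=s_2=1,\qquad s_3\le\sqrt t,\qquad\sum_ns_n^4\le2(1+t^2)^N+1\le2e^{k+1}+1.$$
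The last bound does not depend on $t$. Since $\Phi(x)=o(x^4)$, we can choose $t=t(k)$ so small that
$$\sum_{n\ge3}\Phi\big(s_n(H_{\varphi_k})\big)\le2^{-k}.\tag{12}$$

**Conclusion.** Place the $\varphi_k$ in disjoint sets of variables. They vanish at $0$, so they are orthonormal, and $\varphi=\sum_k\varphi_k/k$ belongs to $H^2(\mathbb T^\infty)$.

Replacing the row and column of $H_\varphi$ indexed by $0$ with zeros is a bounded perturbation of rank at most 2. What remains is a compression of the compact operator $D=\bigoplus_kk^{-1}H_{\varphi_k}$. Thus $H_\varphi$ is compact and $s_{n+2}(H_\varphi)\le s_n(D)$. By (12),
$$\sum_{n\ge3}\Phi(s_n(H_\varphi))\le\sum_k\big(2\Phi(1/k)+2^{-k}\big)<\infty.$$

Suppose that $H_\varphi$ has a symbol $\psi\in L^q$ with $q>2$. We may assume $q<\infty$. With $r=q/(q-1)$, (11) gives
$$1/k=\langle\varphi_k,\psi\rangle\le\|\psi\|_q\,e^{-c_rk/r}$$
for all $k$, which is impossible. ∎

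## 5. Proof of Theorem C

On the full space $\mathscr H^2$, the embedding of [4, Theorem 1] produces the Hilbert–Schmidt norm of a matrix rather than its operator norm. We introduce auxiliary variables that favour the operator norm slightly, and amplify this gain by tensor powers.

**The building block.** For $a,b\in\{1,2\}$, put
$$\ell_a=(u_a+v_a)/\sqrt2,\qquad\theta_{ab}=\ell_a\ell_b,\qquad\Theta_{ab}=H_{\theta_{ab}}.$$
The $\Theta_{ab}$ are real symmetric matrices, which we index by the monomials of degree at most 2 in $u_1,v_1,u_2,v_2$. Let $T=(\Theta_{ab})_{a,b}$ be the $2\times2$ block matrix, and let $V$ be the column formed by the same four blocks. Set $\tau=\|T\|$ and $\kappa=\|V\|$.

**Lemma 5.** $\kappa\le\sqrt5<5/2\le\tau$.

*Proof.* We have $\|\theta_{aa}\|_2^2=3/2$ and $\|\theta_{12}\|_2^2=1$, so $\sum_{a,b}\|\theta_{ab}\|_2^2=5$. The vector $e=(\ell_1,\ell_2)$ has $\|e\|^2=2$ and $\langle Te,e\rangle=\sum_{a,b}\langle\ell_a\ell_b,\theta_{ab}\rangle=5$. Hence $\tau\ge5/2$.

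The positive matrix $V^*V=\sum_{a,b}\Theta_{ab}^2$ preserves degree. In each of the degrees 0 and 2 its trace is 5. In degree 1, $\Theta_{12}=\Theta_{21}$ has norm 1, while $\Theta_{11}$ and $\Theta_{22}$ are supported on the orthogonal planes $\operatorname{span}\{u_a,v_a\}$. On these planes they act by
$$\begin{pmatrix}1/2&1\\1&1/2\end{pmatrix},$$
which has norm $3/2$. So in degree 1 the norm of $V^*V$ is at most $2+9/4<5$. ∎

**The embedding.** Given $N$, choose an integer $M\geq1$ with $\kappa^M\sqrt N\le\tau^M$. For $1\le i\le M$, let $\theta^{(i)}_{ab}$ be a copy of the family $\theta_{ab}$ in its own four variables. Introduce further variables $x^{(i)}_{j,a}$ and $y^{(i)}_{k,b}$ for $1\le j,k\le N$. For an $N\times N$ matrix $c=(c_{jk})$, set
$$\varphi_c=\sum_{j,k=1}^Nc_{jk}\prod_{i=1}^M\Big(\sum_{a,b=1}^2\theta^{(i)}_{ab}\,x^{(i)}_{j,a}\,y^{(i)}_{k,b}\Big).$$

**Proposition 6.** $\|H_{\varphi_c}\|=\tau^M\|c\|$.

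*Proof.* Write $[M]=\{1,\dots,M\}$. For each $i$, every monomial of $\varphi_c$ contains exactly one $x^{(i)}$ variable and one $y^{(i)}$ variable, each to the first power.

For a nonzero entry of $H_{\varphi_c}$, let $P$ be the set of $i$ for which the $x^{(i)}$ variable belongs to the row monomial. Define $Q$ in the same way for $y^{(i)}$. The column monomial corresponds to the complementary sets. Thus $H_{\varphi_c}$ splits into blocks indexed by $P,Q\subseteq[M]$, with disjoint rows and disjoint columns.

Up to zero rows and columns, the block $(P,Q)$ equals
$$c^{P,Q}\otimes Z_1\otimes\dots\otimes Z_M.$$
Here $Z_i=T$ if $i$ lies in exactly one of $P,Q$, and $Z_i$ is $V$ or $V^{\mathsf T}$ otherwise. The matrix $c^{P,Q}$ contains each $c_{jk}$ once and has zeros elsewhere. Its row index records $j$ if $P\ne\emptyset$, and $k$ if $Q\ne\emptyset$. Its column index records $j$ if $P\ne[M]$, and $k$ if $Q\ne[M]$. There are three cases.

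- If $(P,Q)$ is $([M],\emptyset)$ or $(\emptyset,[M])$, the block is $c\otimes T^{\otimes M}$ or its transpose. Its norm is $\tau^M\|c\|$.
- If $(P,Q)$ is $([M],[M])$ or $(\emptyset,\emptyset)$, then $c^{P,Q}$ is a single column or row. The block has norm $\kappa^M\|c\|_{\mathcal S_2}\le\kappa^M\sqrt N\|c\|\le\tau^M\|c\|$.
- Otherwise one of the two sets, say $P$, is nonempty and proper. Both indices then record $j$, so $c^{P,Q}$ is a direct sum over $j$. The $j$th summand has Hilbert–Schmidt norm $(\sum_k|c_{jk}|^2)^{1/2}\le\|c\|$. Since $\kappa<\tau$, the block has norm at most $\tau^M\|c\|$. The case of $Q$ is symmetric. ∎

**Proof of Theorem C.** For $\varphi=\sum\rho_nn^{-s}$, write $J_\varphi$ for the matrix (2).

Take $c_{jk}=1/(k-j)$ for $j\ne k$, and $c_{jj}=0$. Hilbert's inequality gives $\|c\|\le\pi$. Testing on the constant vector shows that the upper triangular part $c^+$ satisfies
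$$\|c^+\|\ge\frac1N\sum_{j<k}\frac1{k-j}\ge\log N-1.$$

Turn $\varphi_c$ into a Dirichlet polynomial by assigning distinct primes to its variables. The assignment does not affect $\|H_{\varphi_c}\|$. Fix the primes for the variables of the $\theta^{(i)}_{ab}$. For a large parameter $R$, assign to the variables $x^{(i)}_{j,a}$ the first $2M$ primes after $\exp(R^{2j})$, and to the variables $y^{(i)}_{k,b}$ the first $2M$ primes after $\exp(R^{2k+1})$.

Consider the block $([M],\emptyset)$. By Bertrand's postulate, a row $m$ with index $j$ and a column $n$ with index $k$ satisfy
$$\log m=MR^{2j}+O(1),\qquad\log n=MR^{2k+1}+O(1)\qquad(R\to\infty).$$
Hence $\log n/\log mn$ tends to $1$ if $k\ge j$, and to $0$ otherwise. This finite block of $J_{\varphi_c}$ therefore converges to $c^+\otimes T^{\otimes M}$. By Proposition 6, for large $R$,
$$\|J_{\varphi_c}\|\ge\frac{\log N-2}{\pi}\,\|H_{\varphi_c}\|.$$

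Since $N$ is arbitrary, rescaling gives Dirichlet polynomials $\varphi_\nu$ without constant term, involving disjoint sets of primes, such that $\|H_{\varphi_\nu}\|\le2^{-\nu}$ and $\|J_{\varphi_\nu}\|\ge\nu$. Put $\varphi=\sum_{\nu\geq1}\varphi_\nu$. Then $H_\varphi$ is bounded. Each $J_{\varphi_\nu}$ is a compression of $J_\varphi$, so $J_\varphi$ is unbounded.

Finally, a function $\varphi\in\mathscr H^2$ defines a bounded functional on the weak product exactly when $H_\varphi$ is bounded. It defines a bounded functional on the skew product exactly when $J_\varphi$ is bounded [4, Lemma 10]. By the product rule, the weak product is continuously contained in the skew product. If the two spaces were equal, the open mapping theorem would give them the same bounded functionals, contradicting the example just constructed. ∎
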